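\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.4in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Small points generate an elliptic curve\\ modulo almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

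\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$. We prove unconditionally that, for almost all primes $p$, the group $E(\F_p)$ is generated by points whose $x$-coordinate is a positive integer at most $\exp(C\sqrt{\log p})$. Moreover, for a set of primes of Dirichlet density one, some point of maximal order has $x$-coordinate at most $p^{\varepsilon}$. These are elliptic counterparts of the classical almost-all bounds for the least primitive root. The bound previously available was $p^{1/2+\varepsilon}$.

The main tool is an equidistribution theorem for the Frobenius elements of a cover of the line above a short interval of integers. It allows the degree of the cover to be a power of the length of the interval, and it is proved with an interpolation determinant.
\end{abstract}

\tableofcontents

\section{Introduction}

Our main results, Theorems \ref{thm:gen} and \ref{thm:max}, show that the reduction of an elliptic curve modulo a typical prime $p$ has generators, and points of maximal order, with $x$-coordinate $p^{o(1)}$. Both come from a general statement on finite covers of the affine line, Theorem \ref{thm:cover}. We begin with elliptic curves, where the statements need the least notation.

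\subsection{Main results on elliptic curves}

Fix a monic cubic $f\in\Z[x]$ with distinct roots, and let
\[
E:\ y^2=f(x).
\]
The curve may have complex multiplication, and nothing is assumed about $E(\Q)$. In statements about $E$, the letter $p$ denotes a prime not dividing $6\disc f$, the letter $\ell$ denotes a prime, and implied constants may depend on $E$. We consider two quantities.
\begin{itemize}
\item $G(E,p)$ is the least $H\ge1$ such that $E(\F_p)$ is generated by its points with $x$-coordinate in $\{1,\dots,H\}$.
\item $r(E,p)$ is the least positive integer which is the $x$-coordinate of a point of maximal order in $E(\F_p)$.
\end{itemize}
When $E(\F_p)$ is cyclic, a point of maximal order is a generator. Thus $r(E,p)$ is the elliptic version of the least primitive root; it was studied from this point of view by Jin and Washington \cite{JW}. The character sum estimates of Kohel and Shparlinski \cite{KS} bound both quantities by $O(p^{1/2+\varepsilon})$. One expects $O(p^{\varepsilon})$, as for the least primitive root, but we know of no earlier unconditional improvement of the exponent $1/2$, even for almost all $p$.

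\begin{thm}\label{thm:gen}
There are absolute constants $c,C>0$ with the following property. If $X$ is large in terms of $E$, and $H$ is an integer with $\exp(C\sqrt{\log X})\le H\le X^{1/8}$, then
\[
\#\{p\le X:\ G(E,p)>H\}\ll XH^{-c}.
\]
In particular $G(E,p)\le\exp(2C\sqrt{\log p})$ for a set of primes of natural density one.
\end{thm}

A single point of maximal order must avoid one subgroup for every prime factor of $\#E(\F_p)$, and little is known unconditionally about these factors. We can nevertheless prove the following.

\begin{thm}\label{thm:max}
For every $\varepsilon>0$ we have
\[
\sum_{\substack{p\le X\\ r(E,p)>p^{\varepsilon}}}\frac{\log p}{p}=o(\log X)\qquad(X\to\infty).
\]
In particular $r(E,p)\le p^{\varepsilon}$ for a set of primes of Dirichlet density one.
\end{thm}

\begin{rem}
We do not obtain natural density in Theorem \ref{thm:max}, and neither theorem gives a bound for an individual prime.
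\end{rem}

\subsection{Frobenius elements above a short interval}

Let $Y$ be a geometrically connected and geometrically Galois cover of an open subset of the affine line, defined over $\Q$ and of degree $n$. Modulo a good prime $p$, each point of $Y$ above an integer $t$ has a Frobenius element. We want to know whether these elements are equidistributed as $t$ runs over $1,\dots,H$. For $H$ somewhat larger than $\sqrt p$ one can use Weil's bounds. Theorem \ref{thm:cover} treats much shorter intervals, on average over $p$. If $V_p$ is the normalized variance of the distribution, it gives
\begin{equation}\label{eq:intro}
\sum_{X<p\le X'}\frac{\log p}{p}\,(1+V_p)^s\ll\log\frac{HX'}{X}\qquad(H\le X<X'),
\end{equation}
as long as $n^s$ and the complexity of the equations of $Y$ are below a small power of $H$. The implied constant is absolute. This uniformity in $n$ is what we need: we apply \eqref{eq:intro} to $Q\mapsto x(\ell Q)$, with $\ell$ far larger than any power of $\log p$.

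\subsection{Strategy: bounding collisions of Frobenius elements}

Consider functions on $Y\times Y$. For each point $\xi$ of $Y$ above one of the integers $1,\dots,N$, set the second variable equal to $\xi$ and expand in the first variable around $\xi$. A Wronskian argument produces a non-zero determinant from the resulting Taylor coefficients.

If the order of the expansion is less than $p$, then Frobenius is constant on each of these jets modulo $p$. All the jets with a given Frobenius element therefore lie, modulo $p$, on one curve in $Y\times Y$, a twist of the graph of Frobenius. This makes the determinant divisible by a power of $p$, whose exponent grows with the number of pairs of points having the same Frobenius element. Comparing with the height of the determinant gives \eqref{eq:intro} for $s=1$.

That only shows that $V_p$ is bounded on average. To show that it is small, we apply the same bound to the fibre product of $s$ translates of $Y$. Translates with disjoint branch loci have independent monodromy, so the fibre product is connected. Averaging over the translations replaces $1+V_p$ by $(1+V_p)^s$, while the upper bound does not change.

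For $E$, this controls the characters of $E(\F_p)$ whose order is at most a small power of $H$. Subgroups of larger index are excluded by a pigeonhole argument with heights.

\subsection{Plan of the paper}

Section \ref{sec:background} recalls the classical picture, states two finer results on $E$, and discusses earlier work. Section \ref{sec:covers} contains elementary degree and height bounds for covers, and Section \ref{sec:main} proves Theorem \ref{thm:cover}. Section \ref{sec:ell} collects what we need about elliptic curves. The results on $E$ are proved in Section \ref{sec:app}.

\section{Primitive roots and primitive points: background and general results}\label{sec:background}

\subsection{Character sums}

For the multiplicative group, Burgess \cite{Bu} bounded the least primitive root by $O(p^{1/4+\varepsilon})$. Much more is known for almost all $p$. Linnik \cite{Li} showed that the least quadratic non-residue rarely exceeds $p^\varepsilon$, and Burgess and Elliott \cite{BE} bounded the least primitive root on average by a power of $\log p$; see also \cite{Mar}. These arguments use the large sieve, together with the fact that a product of small integers is again an integer of controlled size. The sum of two points of $E(\F_p)$ with small $x$-coordinates has no reason to have a small $x$-coordinate, so the arguments do not carry over.

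Here is our substitute. For an integer $H\ge4$ put
\[
T=\{1\le t\le H: f(t)\ne0\},\qquad \mathcal{S}_p=\{P\in E(\F_p): x(P)\in T \bmod p\}.
\]
For a character $\chi$ of $E(\F_p)$ and an integer $m\ge1$, define
\[
S_p(\chi)=\frac1{|T|}\sum_{P\in\mathcal S_p}\chi(P),\qquad
\sigma_p=\frac1{|T|}\sum_{t\in T}\Big(\frac{f(t)}p\Big),
\]
\begin{equation}\label{eq:Theta}
\Theta_p(m)=\sigma_p^2+\frac12\sum_{\chi\neq1,\ \chi^m=1}|S_p(\chi)|^2 .
\end{equation}
Note that $S_p(1)=1+\sigma_p$ when $p>H$.

\begin{thm}\label{thm:char}
There is an absolute constant $0<c_1<1$ with the following property. Let $H$ be large in terms of $E$, let $m,s\ge1$ be integers with $(2m)^s\le H^{c_1}$, and let $H^4\le X<X'$. Then
\[
\sum_{X<p\le X'}\frac{\log p}{p}\,\big(1+\Theta_p(m)\big)^s\ll\log\frac{HX'}{X}.
\]
\end{thm}

\subsection{Primitive points}

Lang and Trotter \cite{LT} formulated an elliptic version of Artin's conjecture, predicting how often a given rational point generates $E(\F_p)$. The next theorem is a statement of this kind on average over the points $(t,\sqrt{f(t)})$, for $t$ in a short interval.

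Let $\rho_p$ be the proportion of elements of $E(\F_p)$ which have maximal order. Let $\mathcal M_p(H)$ be the number of points of maximal order in $\mathcal S_p$.

\begin{thm}\label{thm:count}
Fix $0<\gamma<1/4$ and let $H=\lfloor X^\gamma\rfloor$. Then, as $X\to\infty$,
\[
\sum_{X^{4\gamma}<p\le X}\frac{\log p}{p}\,\left|\frac{\mathcal M_p(H)}{H}-\rho_p\right|=o(\log X).
\]
\end{thm}

\subsection{Related work}

The closest results are the upper bound of Kohel and Shparlinski \cite{KS}, which holds for every prime, and the lower bound of Jin and Washington \cite{JW}, who show that $r(E,p)\gg\log\log p$ infinitely often. Konstantinou, Navone and Spencer \cite{KNS} have recently solved a related generation problem for all large $p$, in which the parameter is not confined to a short interval.

Gupta and Murty \cite{GM} determined how often a subgroup of $E(\Q)$ of large rank surjects onto $E(\F_p)$, assuming the generalized Riemann hypothesis. That hypothesis is used for subgroups of intermediate index, and Theorem \ref{thm:char} takes its place here. Our treatment of subgroups of large index, Lemma \ref{lem:large}, adapts the argument of Matthews \cite{Mat} and of \cite{GM}. Unconditional Chebotarev theorems for almost all fields in a family, such as those of \cite{PTW,LTZ}, are designed for fields of fixed degree.

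Several ingredients of the proof of Theorem \ref{thm:cover} are known. The use of the equation $z^p=z$ together with derivatives of order less than $p$ is Stepanov's \cite{Ste}, and the twisted graphs of Frobenius appear in Bombieri's version of his method \cite{Bo}. Interpolation determinants are due to Laurent \cite{La}. Collecting the divisibility of one determinant at many primes underlies Gallagher's larger sieve \cite{Ga} and Salberger's global form \cite{Sa} of Heath-Brown's determinant method \cite{HB}; see \cite{W} for a recent use in connection with Wieferich primes. Amplifying a weak condition by passing to translates with independent monodromy is a technique of Baldi, Binyamini and Urbanik \cite[\S4]{BBU}, who apply it to values of $G$-functions. Lemma \ref{lem:mono} is a form of their monodromy lemma. A related device occurs in the work of D\`ebes and Zannier \cite{DZ}.

\section{Covers and height bounds}\label{sec:covers}

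In Sections \ref{sec:covers} and \ref{sec:main} all implied constants are absolute.

\subsection{Covers of the line}

For a polynomial $F$ over $\Z$, write $\|F\|$ for the sum of the absolute values of its coefficients. Let $F_1,\dots,F_r\in\Z[z,y]$ be monic in $y$, of degrees $n_1,\dots,n_r\ge1$ in $y$. Put
\[
n=\prod_j n_j,\qquad \Delta_j=\disc_yF_j,\qquad\Delta=\prod_j\Delta_j\in\Z[z],
\]
\[
A=\Z[z,y_1,\dots,y_r]/\big(F_1(z,y_1),\dots,F_r(z,y_r)\big),\qquad B=A[1/\Delta].
\]
A ring written as a subscript denotes base change.

\begin{defn}
Let $M\ge2$ be an integer. We call $Y=\Spec B$ a \emph{cover of degree $n$ and size at most $M$} if $\Delta\neq0$, the ring $B_{\Qbar}$ is a domain, and the numbers $r$, $n$, $\deg_zF_j$ and $\log\|F_j\|$ are all at most $M$.
\end{defn}

A cover is finite \'etale of degree $n$ over $U=\Spec\Z[z,1/\Delta]$. The $n$ monomials $y^e=\prod_jy_j^{e_j}$ with $0\le e_j<n_j$ form a basis of $A$ over $\Z[z]$. They satisfy $\sum_je_j<n$.

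Give $z$ weight $1$ and each $y_j$ weight $M$. Let $A(D)$ be the span of the basis monomials $z^ay^e$ of weight at most $D$. Reduction modulo the $F_j$ does not increase weights, so
\[
A(D)A(D')\subset A(D+D').
\]
Moreover $A(D)$ is a direct summand of $A$ of rank at most $n(D+1)$.

\subsection{Degrees and Taylor coefficients}

Crude bounds, polynomial in $M$, will be enough.

\begin{lem}\label{lem:bounds}
There is an absolute integer $\kappa\ge2$ such that the following hold, with $\Lambda=M^\kappa$, for every cover of size at most $M$.
\begin{enumerate}
\item[(1)] The elements $\Delta$, $\Delta z$, $\Delta y_j$ and $y^e$ lie in $A(\Lambda)$. There are $U_j\in\Z[z,y_j]$ of weight at most $\Lambda$ with $U_j\cdot\partial_yF_j(z,y_j)=\Delta_j$ in $A$.
\item[(2)] A non-zero element of $A_{\Qbar}(D)$ has at most $nD$ zeros on $Y(\Qbar)$, counted with multiplicity.
\item[(3)] If $\alpha\in A_{\Qbar}(D)$, then $\Delta^i\,d^i\alpha/dz^i\in A_{\Qbar}(D+i\Lambda)$.
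\item[(4)] Let $k$ be a field over which $\Delta\ne0$, and let $g$ be an automorphism of $Y_k$ over $U_k$. Then $\Delta\cdot g^*y_j\in A_k(\Lambda)$.
\item[(5)] Let $N\ge2$, let $1\le t\le N$ be an integer with $\Delta(t)\ne0$, and let $\xi\in Y(\Qbar)$ lie above $t$. Write $y^e=\sum_ia_i(z-t)^i$ at $\xi$. Then $\Delta(t)^2\le N^\Lambda$, and $\Delta(t)^{2i}a_i$ is an algebraic integer whose conjugates have absolute value at most $N^{\Lambda(i+1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Each assertion remains true when $\Lambda$ is increased, so it suffices to prove each with some $\Lambda=M^{O(1)}$.

If $\alpha$ has weight at most $D$, the coefficient of $y^{e'}$ in $\alpha y^e$ has degree at most $D+\operatorname{wt}(y^e)-\operatorname{wt}(y^{e'})$. Hence the $i$-th coefficient of the characteristic polynomial of $\alpha$ has degree at most $iD$. In particular the norm of $\alpha$ has degree at most $nD$. This proves (2), because a non-zero element of the domain $B_{\Qbar}$ has non-zero norm.

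Apply the same remark to $\partial_yF_j$ in $\Z[z,y]/(F_j)$, whose norm is $\pm\Delta_j$. We get $\deg\Delta_j\le Mn_j(n_j-1)$, and the Cayley--Hamilton theorem gives $U_j$ with the same bound on its weight. Thus $\deg\Delta\le M^3$, and (1) follows.

Since $dy_j/dz=-U_j\,\partial_zF_j/\Delta_j$, the operator $\Delta\,d/dz$ raises weights by at most $M^{O(1)}$. Now (3) follows by induction from
\[
\Delta^{i+1}\alpha^{(i+1)}=\Delta\,(\Delta^i\alpha^{(i)})'-i\Delta'\,\Delta^i\alpha^{(i)}.
\]

For (4), write $F_j(z,y)/(y-y_j)=\sum_ib_{j,i}\,y^i$. By Euler's formula, the basis dual to $(y^e)$ for the trace form is $\big(\Delta^{-1}\prod_jb_{j,e_j}U_j\big)$. So, with $\beta=g^*y_j$,
\[
\Delta\beta=\sum_e\operatorname{Tr}(\beta y^e)\prod_{i}b_{i,e_i}U_i .
\]
The element $\beta$ is a root of $F_j(z,\cdot)$. In an algebraic closure of $k(z)$, every root of an $F_i$ is integral over $k[z]$ and has degree at most $M$ at infinity. Hence each trace is a polynomial of degree at most $Mn$, which gives (4).

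For (5), let $\delta=\partial_yF_j(t,y_j(\xi))$. This algebraic integer divides $\Delta(t)$. Substitute $z=t+\Delta(t)^2u$ and $y_j=y_j(\xi)+\delta v$ in $F_j=0$, and divide by $\delta^2$. The result expresses $v$ as a polynomial in $u,v$ with integral coefficients, each monomial of which is divisible by $u$ or by $v^2$. Thus $v$ is a power series in $u$ with integral coefficients, which proves the integrality.

Finally, $\log\|\Delta\|\le M^{O(1)}$, so $\Delta$ and $\Delta'$ are bounded by $N^{M^{O(1)}}$ on $|z-t|\le1$. As $|\Delta(t)|\ge1$, there is a disc of radius $N^{-M^{O(1)}}$ around $t$ containing no zero of $\Delta$. On it every branch of $y_j$ is holomorphic and bounded by $\|F_j\|(N+1)^M$. Cauchy's inequality completes the proof.
\end{proof}

\section{Main result on covers}\label{sec:main}

\subsection{Statement of the main theorem}

Let $Y$ be a cover and $p$ a prime. Write $\Fr$ for the $\Fbar$-morphism $(z,y_j)\mapsto(z^p,y_j^p)$ from $Y_{\Fbar}$ to itself.

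\begin{defn}
Let $I$ be a set of integers on which $\Delta$ does not vanish identically. A prime $p$ is \emph{admissible for $(Y,I)$} if it divides none of the non-zero integers $\Delta(t)$, $t\in I$, and if we are given a group $G_p$ of $n$ automorphisms of $Y_{\Fbar}$ over $U_{\Fbar}$ which acts freely on $Y(\Fbar)$.
\end{defn}

Let $p$ be admissible, and let $t\in I$ with $\Delta(t)\ne0$. The fibre above $t$ is stable under $\Fr$, and $G_p$ acts simply transitively on it. So each point $\xi$ of this fibre has a \emph{Frobenius element}, the unique $g\in G_p$ with $\Fr(\xi)=g(\xi)$. Let $\nu_p(t,g)$ be the number of points above $t$ with Frobenius element $g$. Put $\nu_p(t,g)=0$ if $\Delta(t)=0$.

Given $H$, let $T=\{1\le t\le H:\Delta(t)\neq0\}$, and define
\[
\mu_p(g)=\frac1{n|T|}\sum_{t\in T}\nu_p(t,g),\qquad V_p=n\sum_{g\in G_p}\Big(\mu_p(g)-\frac1n\Big)^2 .
\]
Thus $\mu_p$ is a probability measure on $G_p$, and $1+V_p=n\sum_g\mu_p(g)^2$.

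\begin{thm}\label{thm:cover}
There is an absolute constant $C_1\ge1$ with the following property. Let $Y$ be a cover of degree $n\ge2$ and size at most $M$. Let $s,H\ge1$ be integers with $H\ge(Mn^s)^{C_1}$, and let $H\le X<X'$. If $\mathcal P$ is a set of primes in $(X,X']$ which are admissible for $(Y,\Z\cap[-2H,2H])$, then
\[
\sum_{p\in\mathcal P}\frac{\log p}{p}\,(1+V_p)^s\ll\log\frac{HX'}{X}.
\]
\end{thm}

We deduce the theorem from the following estimate, which is essentially the case $s=1$.

\begin{prop}\label{prop:basic}
There is an absolute constant $C_0$ with the following property. Let $Y$ be a cover of degree $n$ and size at most $M$. Let $N\ge M^{C_0}$ be an integer, and let $X\ge N^2$. If $\mathcal P$ is a set of primes in $(X,XN^{1/4}]$ which are admissible for $(Y,\{1,\dots,N\})$, then
\[
\sum_{p\in\mathcal P}\frac{\log p}{p}\,\mathcal C_p\ll\log N,\qquad\text{where}\quad
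\mathcal C_p=\frac1{nN^2}\sum_{g\in G_p}\Big(\sum_{t=1}^N\nu_p(t,g)\Big)^2 .
\]
\end{prop}

\subsubsection{A monodromy lemma}

For $\mathbf D=(D_1,\dots,D_s)\in\Z^s$, let $Y^{\mathbf D}$ be defined by the $rs$ polynomials $F_j(z+D_i,y)$. It is the fibre product of $s$ translates of $Y$. Call $\mathbf D$ \emph{good} if the sets $\Sigma_i\subset\C$ of zeros of $\Delta(z+D_i)$ are pairwise disjoint.

\begin{lem}[cf.\ {\cite[Lemma 4.3]{BBU}}]\label{lem:mono}
If $\mathbf D$ is good, then $Y^{\mathbf D}_{\Qbar}$ is irreducible.
\end{lem}

\begin{proof}
Choose a standard system of loops generating $\pi_1(\C\setminus\bigcup_i\Sigma_i)$, one around each puncture. The loops around the points of $\Sigma_i$ generate $\pi_1(\C\setminus\Sigma_i)$, and they are trivial in $\pi_1(\C\setminus\Sigma_{i'})$ for $i'\ne i$. The map to $\prod_i\pi_1(\C\setminus\Sigma_i)$ is therefore onto. This product acts transitively on the product of the fibres, so the smooth curve $Y^{\mathbf D}(\C)$ is connected.
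\end{proof}

\subsection{Preliminary constructions}\label{sec:constr}

We work in the setting of Proposition \ref{prop:basic}. Since $M\ge2$ and $C_0$ is at our disposal, we may assume that $N$ is large and that $\Lambda\le N^{1/100}$. Put
\begin{equation}\label{eq:param}
d=\lfloor XN^{1/4}\rfloor,\qquad c=\lfloor N^{1/2}\rfloor,\qquad L=n^2cd,\qquad
\tau=\Big\lceil(1+10N^{-1/2})\frac{ncd}{N}\Big\rceil .
\end{equation}
Then $d\ge N^2$ and $\Lambda\tau\le d/4$. Every $p\in\mathcal P$ satisfies
\begin{equation}\label{eq:range}
\tau<p\le d\le N^{1/4}p .
\end{equation}

\subsubsection{An interpolation determinant}

Let $\Xi\subset Y(\Qbar)$ be the set of points above the integers $1\le t\le N$ with $\Delta(t)\ne0$. Thus $n(N-\Lambda)\le|\Xi|\le nN$. We form a matrix whose $L$ columns are indexed by the tensors
\[
\alpha\otimes\beta=z^ay^e\otimes z^by^{e'},\qquad 0\le a<d,\quad 0\le b<c,
\]
and whose rows are indexed by the pairs $(\xi,i)$ with $\xi\in\Xi$ and $0\le i<\tau$. If $\xi$ lies above $t$, the entry is
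\[
\Delta(t)^{2i}\,\frac{\alpha^{(i)}(\xi)}{i!}\,\beta(\xi).
\]

\begin{lem}\label{lem:zero}
This matrix has rank $L$.
\end{lem}

\begin{proof}
Suppose that a non-zero tensor lies in the kernel. Write it as $\sum_{h=1}^\rho\alpha_h\otimes\beta_h$ with $\rho$ minimal. Then $\rho\le nc$, the $\alpha_h\in A_{\Qbar}(d+\Lambda)$ are linearly independent over $\Qbar$, and the $\beta_h\in A_{\Qbar}(c+\Lambda)$ are non-zero.

The Wronskian $W$ of the $\alpha_h$ is non-zero because $B_{\Qbar}$ is a domain. By Lemma \ref{lem:bounds}(2) and (3), it has at most $n\big(\rho(d+\Lambda)+\rho^2\Lambda\big)$ zeros on $Y(\Qbar)$.

On the other hand, $\beta_1(\xi)\ne0$ for at least $n(N-c-2\Lambda)$ points $\xi\in\Xi$. At such a point the non-trivial combination $\sum_h\beta_h(\xi)\alpha_h$ vanishes to order at least $\tau$. So $W$ vanishes there to order at least $\tau-\rho+1$. Hence
\[
(N-c-2\Lambda)(\tau-nc)\le nc\,(d+\Lambda+nc\Lambda).
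\]
The left side is at least $ncd(1-2N^{-1/2})(1+9N^{-1/2})$, and the right side is at most $ncd(1+N^{-1})$. This is a contradiction.
\end{proof}

Fix $L$ linearly independent rows, and let $\mathfrak D\neq0$ be their determinant. The number of rows that have been omitted is at most
\begin{equation}\label{eq:omit}
nN\tau-L\le 11LN^{-1/2}.
\end{equation}
By Lemma \ref{lem:bounds}(5) the entries are algebraic integers, with conjugates bounded by
\[
\tau(N+1)^dN^{\Lambda\tau+c+\Lambda}\le N^{2d}.
\]
So $\mathfrak D$ is an algebraic integer, and each of its conjugates satisfies
\begin{equation}\label{eq:height}
\log|\mathfrak D|\le 3dL\log N .
\end{equation}

\subsubsection{Rows with a common Frobenius element}

Fix $p\in\mathcal P$ and an embedding $\Qbar\subset\Qbar_p$. Let $\OO$ be the ring of integers of the maximal unramified extension of $\Q_p$. Since $p$ is admissible, the points of $\Xi$ are $\OO$-points of $Y$, and each fibre maps bijectively onto its reduction.

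Fix $g\in G_p$, and let $\Xi_g\subset\Xi$ consist of the points whose reduction has Frobenius element $g$. Put
\[
J=\prod_{\xi\in\Xi_g}\OO[u]/(u^\tau).
\]
There are two homomorphisms $B_\OO\to J$. The first is Taylor expansion at $\xi$ in $u=z-t$; we suppress it from the notation. The second is evaluation at $\xi$, written $\beta\mapsto\beta^\flat$. Up to multiplying rows by units, the part of the column $\alpha\otimes\beta$ in the rows belonging to $\Xi_g$ is the element $\alpha\beta^\flat$ of $J$.

\begin{lem}\label{lem:padic}
Let $K$ be an integer with $1\le K\le nN^{1/4}$. There is an $\OO$-submodule $\mathfrak M\subset J$, generated by at most $4Kncp$ elements, such that every column $\alpha\beta^\flat$ lies in $\mathfrak M+p^KJ$.
\end{lem}

\begin{proof}
Put $B^{(i)}=\Delta^{-i}A_\OO(i\Lambda)$. By Lemma \ref{lem:bounds}(1) this is an increasing filtration of $B_\OO$, with $B^{(i)}B^{(i')}\subset B^{(i+i')}$ and $z,y_j,\Delta_j^{-1}\in B^{(1)}$. Since $\Delta$ is a non-zero-divisor in $A_{\Fbar}$, we also have $B^{(i)}\cap pB_\OO=pB^{(i)}$.

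\emph{Step 1: reduction modulo $p$.} Let $\Phi=(g^{-1}\circ\Fr)^*$, an endomorphism of $B_{\Fbar}$. Since $\tau<p$, the morphism $\Fr$ is constant on the jet at $\xi$ modulo $p$. Its value there is $g(\xi)$. Hence
\begin{equation}\label{eq:step}
\beta^\flat\equiv\Phi(\beta)\pmod{pJ}\qquad(\beta\in B_\OO).
\end{equation}
In particular $z^\flat=z^p+p\eta$ for some $\eta\in J$.

Fix $j$. Lemma \ref{lem:bounds}(4) shows that $\Phi(y_j)$ lifts to an element $\Psi\in B^{(p)}$. By \eqref{eq:step}, $y_j^\flat=\Psi+v$ with $v\in pJ$. The element $\Upsilon=U_j(z^p,\Psi)/\Delta_j(z)^p$ lies in $B^{(\Lambda p+p)}$. Applying $\Phi$ to the identities $F_j=0$ and $U_j\,\partial_yF_j=\Delta_j$ gives
\[
F_j(z^p,\Psi)\equiv0,\qquad \Upsilon\cdot\partial_yF_j(z^p,\Psi)\equiv1\pmod{pB_\OO}.
\]

\emph{Step 2: lifting modulo $p^K$.} Put $q=3\Lambda p$. With indeterminates $Z$ and $V$, write
\[
V-\Upsilon\, F_j(z^p+Z,\Psi+V)=\sum_{a,b\ge0}c_{ab}Z^aV^b .
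\]
The total degree of $F_j$ is at most $2M$, so all $c_{ab}$ lie in $B^{(q)}$. By Step 1, $c_{00}$ and $c_{01}$ lie in $pB^{(q)}$. As $F_j(z^\flat,y_j^\flat)=0$, the element $v$ is a fixed point of the map
\[
\mathcal N:\ V\longmapsto\sum_{a,b}c_{ab}\,(p\eta)^aV^b ,
\]
which is a $p$-adic contraction of $pJ$. So $v$ is the limit of the iterates $\mathcal N^i(0)$.

Write $[\eta]_{\le h}$ for polynomials in $\eta$ of degree at most $h$. We claim that $\mathcal N$ preserves the module
\[
\sum_{h\ge1}p^h\,B^{((2h-1)q)}[\eta]_{\le h}.
\]
For the terms $(a,b)=(0,0)$ and $(0,1)$ this holds because $c_{00},c_{01}\in pB^{(q)}$. Every other term has $2a+b\ge2$. Substitute for its $b$ factors $V$ elements of the summands $h_1,\dots,h_b$, and put $h=a+\sum_ih_i$. The result is $p^h$ times a polynomial in $\eta$ of degree at most $h$. Its coefficients have filtration index at most
\[
q+\sum_i(2h_i-1)q=(2h+1-2a-b)q\le(2h-1)q .
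\]
This proves the claim.

Now consider the subring $\mathcal R=\sum_{h\ge0}p^hB^{(2hq)}[\eta]_{\le h}$ of $J$. We have shown that
\[
y_j^\flat\in B^{(p)}\mathcal R+p^KJ\ \text{ for all }j,\qquad z^\flat\in\OO[z]_{\le p}\,\mathcal R .
\]

\emph{Step 3: counting generators.} It follows that every column $z^ay^e(z^by^{e'})^\flat$ lies in
\[
\OO[z]_{\le d+cp}\,B^{(n+np)}\,\mathcal R+p^KJ\ \subset\ \OO[z]_{\le2cp}\,B^{(2Kq)}[\eta]_{\le K-1}+p^KJ .
\]
Here we used $d\le cp$ and $n+np\le2q$. Furthermore $2Kq\Lambda=6K\Lambda^2p\le cp$. So $\OO[z]_{\le2cp}\,B^{(2Kq)}$ is contained in $\Delta^{-2Kq}A_\OO(3cp)$, which has rank at most $4ncp$. There are $K$ powers of $\eta$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

\subsubsection{Proof of Proposition \ref{prop:basic}}

Keep the notation of \S\ref{sec:constr}. Let $R_g$ be the number of rows of $\mathfrak D$ belonging to $\Xi_g$, so that $\sum_gR_g=L$. Put $K_g=\lfloor R_g/(8ncp)\rfloor$. By \eqref{eq:range}, $K_g\le nd/(8p)\le nN^{1/4}$.

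Suppose that $K_g\ge1$. Project the module of Lemma \ref{lem:padic} to the $R_g$ chosen rows. Its image lies in a direct summand of $\OO^{R_g}$ of rank at most $4K_gncp\le R_g/2$. So, after invertible row operations within this block, at least $R_g/2$ rows are divisible by $p^{K_g}$. The blocks are disjoint, and therefore
\begin{equation}\label{eq:val1}
v_p(\mathfrak D)\ge\sum_g\frac{K_gR_g}{2}\ge\frac1{16ncp}\sum_gR_g^2-\frac L2 .
\end{equation}

Write $\tau|\Xi_g|=R_g+O_g$, where $O_g$ counts the omitted rows. Then $R_g^2\ge\frac12\tau^2|\Xi_g|^2-O_g^2$. We have $\sum_g|\Xi_g|^2=nN^2\mathcal C_p$ and $\tau\ge L/(nN)$. Together with \eqref{eq:omit}, this gives
\[
\sum_gR_g^2\ge\frac{L^2\mathcal C_p}{2n}-\frac{121L^2}{N}\ge\frac{L^2}{2n}(\mathcal C_p-1).
\]
Since $L=n^2cd$, inequality \eqref{eq:val1} becomes
\[
v_p(\mathfrak D)\ge\frac{dL}{32p}(\mathcal C_p-1)-\frac L2 .
\]

This holds for every $p\in\mathcal P$ and every embedding of $\Qbar$ in $\Qbar_p$. Taking the norm of $\mathfrak D$ and using \eqref{eq:height}, we obtain
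\[
\sum_{p\in\mathcal P}\Big(\frac{dL}{32p}(\mathcal C_p-1)-\frac L2\Big)\log p\le3dL\log N .
\]
Finally, $\sum_{p\le d}\log p\ll d$ and $\sum_{X<p\le d}(\log p)/p\ll\log N$. The proposition follows. \qed

\subsubsection{Averaging over translates}

We now place ourselves in the setting of Theorem \ref{thm:cover}, with $C_1$ large. Let $N=\lfloor H^{1/2}\rfloor$. The interval $(X,X']$ is covered by $O(1+\log(X'/X)/\log H)$ intervals $(X_1,X_1N^{1/4}]$ with $X_1\ge X\ge N^2$. So we may assume that $\mathcal P$ lies in one of them, and we must prove the bound $O(\log H)$.

Let $\mathbf D$ be uniformly distributed on $\{-N,\dots,H-1\}^s$. For $\mathbf g\in G_p^s$ put
\[
a_{p,\mathbf D}(\mathbf g)=\frac1{n^sN}\sum_{t=1}^N\ \prod_{i=1}^s\nu_p(t+D_i,g_i).
\]
These numbers are non-negative, and their sum over $\mathbf g$ is at most $1$.

For fixed $t$, the integers $t+D_i$ are independent, and each is uniform on an interval of $H+N$ integers containing $\{1,\dots,H\}$. Since $|T|\ge H-M^3$, the mean over $\mathbf D$ satisfies
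\[
\Av_{\mathbf D}\,a_{p,\mathbf D}(\mathbf g)\ge\Big(\frac{|T|}{H+N}\Big)^s\prod_i\mu_p(g_i)\ge\frac12\prod_i\mu_p(g_i).
\]
Squaring, summing over $\mathbf g$ and using convexity, we find
\begin{equation}\label{eq:tensor}
(1+V_p)^s\le4\,\Av_{\mathbf D}\Big[n^s\sum_{\mathbf g}a_{p,\mathbf D}(\mathbf g)^2\Big].
\end{equation}

If $\mathbf D$ is not good, then some $D_i-D_{i'}$ with $i\ne i'$ is a difference of two zeros of $\Delta$. This has probability at most $s^2M^6/H\le n^{-s}$. Such $\mathbf D$ contribute at most $4$ to the right side of \eqref{eq:tensor}.

If $\mathbf D$ is good, then by Lemma \ref{lem:mono} the scheme $Y^{\mathbf D}$ is a cover of degree $n^s$ and size at most some $M'\ll Mn^s\log H$. We have $N\ge M'^{\,C_0}$ when $C_1$ is large. Each $p\in\mathcal P$ is admissible for $(Y^{\mathbf D},\{1,\dots,N\})$, with the group $G_p^s$. The bracket in \eqref{eq:tensor} is exactly the quantity $\mathcal C_p$ attached to $Y^{\mathbf D}$.

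Multiply \eqref{eq:tensor} by $(\log p)/p$, sum over $\mathcal P$, and apply Proposition \ref{prop:basic} for each good $\mathbf D$. This proves the theorem. \qed

\section{Recollections on elliptic curves}\label{sec:ell}

\subsection{Division covers}

For $m\ge1$ write $x(mQ)=\phi_m(x(Q))/\psi_m^2(x(Q))$. Here $\phi_m,\psi_m^2\in\Z[x]$, the polynomial $\phi_m$ is monic of degree $m^2$, and $\deg\psi_m^2=m^2-1$ \cite[Exercise 3.7]{Si}. The doubling recursions for the $\psi_m$ are quartic, and they give $\log\|\phi_m\|,\ \log\|\psi_m^2\|\ll m^2$. Let $Y_m$ be defined by
\[
F_1=\phi_m(y)-z\,\psi_m^2(y),\qquad F_2=y^2-f(z).
\]

\begin{lem}\label{lem:div}
The scheme $Y_m$ is a cover of degree $2m^2$ and size $O(m^2)$, and its polynomial $\Delta$ has the same zeros as $f$. Let $H\ge m$ be large in terms of $E$, and let $p>H^4$. Then $p$ is admissible for $(Y_m,\Z\cap[-2H,2H])$, and $V_p\ge\Theta_p(m)$.
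\end{lem}

\begin{proof}
Work over $\Qbar$, or over $\Fbar$ with $p\nmid2m\disc f$. If $f(t)\ne0$, there are $2m^2$ points $Q$ with $x(mQ)=t$, and they have $m^2$ distinct $x$-coordinates. So $F_1(t,\cdot)$ is separable. As $\Delta_2=4f$, the polynomials $\Delta$ and $f$ have the same zeros. The map
\[
E\setminus E[2m]\longrightarrow Y_m,\qquad Q\longmapsto\big(x(mQ),\,x(Q),\,y(mQ)\big)
\]
is a morphism of finite \'etale covers of $\{f\ne0\}$ and is bijective on fibres. It is therefore an isomorphism. This proves the first assertion.

The $2m^2$ maps $Q\mapsto\epsilon Q+R$, with $\epsilon=\pm1$ and $R\in E[m]$, preserve $x(mQ)$ and act freely on $E\setminus E[2m]$. We take them as $G_p$. Since $p>H^4$ exceeds $|f(t)|$ for $|t|\le2H$, the prime $p$ is admissible.

Under our isomorphism, $\Fr$ becomes the Frobenius endomorphism $\pi$ of $E$. A point above $t$ has a Frobenius element $(\epsilon,R)$ with $\epsilon=\big(\frac{f(t)}p\big)$. Thus the elements with $\epsilon=-1$ have total mass $(1-\sigma_p)/2$, and Cauchy--Schwarz gives
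\[
2m^2\sum_R\mu_p(-1,R)^2\ge\tfrac12(1-\sigma_p)^2 .
\]

For $\epsilon=1$, put $\Gamma=E(\F_p)$ and $I=(\pi-1)E[m]$. Let $P\in\Gamma$. As $Q$ runs over the solutions of $mQ=P$, the point $\pi Q-Q$ runs uniformly over a coset of $I$ in $E[m]$. This defines an injection $\Gamma/m\Gamma\to E[m]/I$. It is a bijection, because both groups have order $|\Gamma[m]|$.

For a class $a\in\Gamma/m\Gamma$, let $\lambda(a)=|\mathcal S_p\cap a|/|T|$. Then $\mu_p(1,R)=\lambda(a)/(2|I|)$ for every $R$ in the coset corresponding to $a$. By Parseval's identity,
\[
2m^2\sum_R\mu_p(1,R)^2=\frac{|\Gamma/m\Gamma|}{2}\sum_a\lambda(a)^2=\frac12\sum_{\chi^m=1}|S_p(\chi)|^2 .
\]
Adding the two contributions and using $S_p(1)=1+\sigma_p$, we get $1+V_p\ge1+\Theta_p(m)$.
\end{proof}

\subsection{Subgroups of large index}

\begin{lem}\label{lem:large}
Let $H$ be large in terms of $E$, and let $X\ge H^4$ and $\mathcal L\ge1$. Let $k\ge1$ be an integer, and suppose that $kH^{-1/3}\le\alpha\le1$. Call a prime $p\in(X,2X]$ exceptional if some subgroup of $E(\F_p)$ of index at least $\mathcal L$ contains at least $2\alpha|T|$ points of $\mathcal S_p$. The number of exceptional primes is
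\[
\ll k^2\,(12/\alpha)^k\,X^{1+2/k}\,\mathcal L^{-1}.
\]
\end{lem}

\begin{proof}
For $t\in T$ fix a point $P_t=(t,\sqrt{f(t)})\in E(\Qbar)$. Call $(t_1,\dots,t_k)\in T^k$ \emph{free} if no $P_{t_i}$ is torsion and the $f(t_i)$ lie in distinct classes of $\Q^\times/\Q^{\times2}$. The points of a free tuple are linearly independent, since the Galois group acts on them through distinct characters.

Only $O(1)$ of the $P_t$ are torsion, by Northcott's theorem. We claim that each square class contains $f(t)$ for only $O(H^{1/2}\log H)$ values $t\in T$. Indeed, represent the class by an integer $a$ with $|a|\ll H^3$. For every large prime $\ell\le H^{1/2}$ not dividing $a$, Hasse's bound shows that $af(t)$ is a non-residue for at least $\ell/3$ classes $t\bmod\ell$. There are $\gg H^{1/2}/\log H$ such primes, so the claim follows from the large sieve \cite[Theorem 7.14]{IK}. Choosing the entries one at a time, we see that any subset of $T$ with at least $\alpha|T|$ elements supports at least $(\alpha|T|/2)^k$ free tuples.

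Fix a free tuple, and let $\mathbb K$ be the field generated by its points, so that $[\mathbb K:\Q]\le2^k$. We count the $p\in(X,2X]$ for which these points reduce, modulo a prime $\mathfrak p$ of $\mathbb K$ above $p$, into a subgroup of $E(\F_p)$ of index at least $\mathcal L$. Such a subgroup has order at most $Z=4X/\mathcal L$, and we may assume that $Z\ge1$. By the pigeonhole principle there is a non-zero vector $(a_i)\in\Z^k$ with $|a_i|\le Z^{1/k}$ such that $R=\sum_ia_iP_{t_i}$ reduces to $O$.

Since $R\neq O$, the coordinate $x(R)$ has a pole at $\mathfrak p$. The canonical height is a quadratic form, and it differs from $\frac12h\circ x$ by $O(1)$ on $E(\Qbar)$, where $h$ is the absolute logarithmic height. Hence $h(x(R))\ll k^2Z^{2/k}\log H$. A given vector therefore accounts for at most
\[
[\mathbb K:\Q]\,h(x(R))/\log X\ll2^kk^2Z^{2/k}
\]
primes. There are at most $3^kZ$ vectors, so the tuple accounts for $O(k^26^kX^{1+2/k}/\mathcal L)$ primes.

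Every exceptional prime is counted by at least $(\alpha|T|/2)^k$ of the $|T|^k$ tuples. The lemma follows.
\end{proof}

\subsection{Prime divisors of the group order}

\begin{lem}\label{lem:order}
Uniformly in the prime $\ell$ and in $X\ge3$,
\[
\sum_{\substack{p\le X\\ \ell\mid\#E(\F_p)}}\frac{\log p}{p}\ll\frac{\log X}{\ell}+\ell\log\ell .
\]
\end{lem}

\begin{proof}
The number of Galois orbits on $E[\ell]\setminus\{O\}$ is bounded in terms of $E$. Indeed, the image of Galois contains a subgroup of bounded index in $\mathrm{GL}_2(\F_\ell)$ or, in the CM case, in the unit group of $\operatorname{End}(E_{\Qbar})/\ell$ \cite{Se72}. Let $K_1,\dots,K_b$ be the number fields attached to the orbits. Their degrees add up to $\ell^2-1$.

A Galois extension of $\Q$ of degree $n$ has root discriminant at most $n$ times the product of its ramified primes \cite[Proposition 6]{Se81}. Applying this to $\Q(E[\ell])$ gives $\sum_i\log|\disc K_i|\ll\ell^2\log\ell$.

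For every number field $K$ and $1<\sigma\le2$, the Hadamard factorization of $\zeta_K$ gives the standard inequality
\[
-\frac{\zeta_K'}{\zeta_K}(\sigma)\le\frac1{\sigma-1}+1+\frac12\log|\disc K| ;
\]
see the proof of \cite[Lemma 3]{St}. If $p\ne\ell$ and $\ell\mid\#E(\F_p)$, then Frobenius fixes at least $\ell-1$ non-zero points of $E[\ell]$. So the $K_i$ have, between them, at least $\ell-1$ primes of norm $p$. Taking $\sigma=1+1/\log X$ and summing over $i$ proves the lemma.
\end{proof}

\section{Small points and applications}\label{sec:app}

\subsection{Character sums: proof of Theorem \ref{thm:char}}

Take $c_1=1/(5C_1)$. For the cover $Y_m$ we have $Mn^s\ll m^2(2m^2)^s\le(2m)^{4s}\le H^{4c_1}$. Hence $(Mn^s)^{C_1}\le H$ once $H$ is large in terms of $E$. The result now follows from Theorem \ref{thm:cover} and Lemma \ref{lem:div}. \qed

\medskip

In what follows we use Theorem \ref{thm:char} with the largest permitted exponent. For $2m\le H^{c_1}$ this is
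\begin{equation}\label{eq:sm}
s_m=\Big\lfloor\frac{c_1\log H}{\log2m}\Big\rfloor\ge\frac{c_1\log H}{2\log2m}.
\end{equation}

\subsection{Small generators: proof of Theorem \ref{thm:gen}}

There are at most $X/H$ primes below $X^{1/2}$. So it suffices to bound the number of $p\in(X_1,2X_1]$ with $G(E,p)>H$ by $O(X_1H^{-c})$, for $X^{1/2}\le X_1\le X$. Note that $X_1\ge H^4$.

By Theorem \ref{thm:char} and \eqref{eq:sm}, for each $m$ with $2m\le H^{c_1}$ we have
\begin{equation}\label{eq:markov}
\#\big\{p\in(X_1,2X_1]:\ 1+\Theta_p(m)\ge(2m)^{1/16}\big\}\ll X_1H^{-c_1/32}.
\end{equation}
The case $m=1$ allows us to discard the primes with $|\sigma_p|>1/2$.

Let $p$ be a remaining prime with $G(E,p)>H$. Then $\mathcal S_p$ lies in a subgroup of some prime index $\ell$. Put $\mathcal L=H^{c_1/64}$.

Suppose first that $\ell\le\mathcal L$. The $\ell-1$ non-trivial characters of the quotient satisfy $S_p(\chi)=1+\sigma_p\ge1/2$. Hence
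\[
1+\Theta_p(\ell)\ge1+\frac{\ell-1}8\ge\ell^{1/8}\ge(2\ell)^{1/16}.
\]
Summing \eqref{eq:markov} over $\ell\le\mathcal L$, we see that this happens for $O(X_1/\mathcal L)$ primes.

Suppose next that $\ell>\mathcal L$. We have $|\mathcal S_p|\ge|T|/2$, so Lemma \ref{lem:large} applies with $\alpha=1/4$ and $k=\lceil\sqrt{\log X}\,\rceil$. It bounds the number of these primes by
\[
O\big(X_1\exp(7\sqrt{\log X})/\mathcal L\big).
\]
This is $O(X_1\mathcal L^{-1/2})$ if $C$ is large enough. The estimate of the theorem follows, with $c=c_1/128$.

For the last assertion take $H=\lceil\exp(C\sqrt{\log X})\rceil$. This is at most $\exp(2C\sqrt{\log p})$ when $p>X^{1/2}$, and $XH^{-c}=o(X/\log X)$. \qed

\subsection{Points of maximal order}

Fix $\gamma$ and let $H=\lfloor X^\gamma\rfloor$. Implied constants may now depend on $\gamma$, and $o(1)$ refers to $X\to\infty$. For a function $F$ on the primes write
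\[
\Av\,F=\frac1{\log X}\sum_{X^{4\gamma}<p\le X}\frac{\log p}{p}\,F(p).
\]
This is integration against a measure of total mass at most $1+o(1)$. For $2m\le H^{c_1}$, Theorem \ref{thm:char} and the inequality $(1+\Theta)^s\ge s\Theta$ give
\begin{equation}\label{eq:mom}
\Av\,\big(1+\Theta_p(m)\big)^{s_m}\ll1,\qquad\Av\,\Theta_p(m)\ll\frac{\log2m}{\log X}.
\end{equation}

Write $\Gamma=E(\F_p)$, and let $e$ be its exponent. For $\ell\mid\#\Gamma$, let $\Gamma_\ell$ be the kernel of multiplication by $e/\ell$. It is a proper subgroup containing $\ell\Gamma$, and a point has maximal order exactly when it lies in no $\Gamma_\ell$.

Fix an integer $w\ge2$, and put
\[
u_p=\sum_{\ell>w,\ \ell\mid\#\Gamma}\frac1\ell .
\]

\begin{lem}\label{lem:u}
We have $\Av\,u_p\ll1/w+o(1)$, with an implied constant independent of $w$.
\end{lem}

\begin{proof}
Let $Z_0=\log X/\log\log X$. By Lemma \ref{lem:order}, the primes $\ell\le Z_0$ contribute
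\[
\ll\sum_{w<\ell\le Z_0}\Big(\frac1{\ell^2}+\frac{\log\ell}{\log X}\Big)\ll\frac1w+o(1).
\]
The sum of $1/\ell$ over all primes in $(Z_0,\log X]$ is $o(1)$, by Mertens' theorem. Finally $\#\Gamma$ has $O(\log X/\log\log X)$ prime factors above $\log X$, and these also contribute $o(1)$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:count}}

Since $|T|=H+O(1)$, it suffices to show that the bounded quantity
\[
\mathcal E_p=\big|\mathcal M_p(H)/|T|-\rho_p\big|
\]
satisfies $\Av\,\mathcal E_p=o(1)$. In doing so we may discard any set of primes of measure $o(1)$.

Let $m=\prod_{\ell\le w}\ell$. Consider the indicator function of the points lying in no $\Gamma_\ell$ with $\ell\le w$. It factors through $\Gamma/m\Gamma$, and its mean $\rho_{p,w}$ satisfies $0\le\rho_{p,w}-\rho_p\le u_p$. Expand it in characters and apply Cauchy--Schwarz and Parseval. Its sum over $\mathcal S_p$, divided by $|T|$, then differs from $\rho_{p,w}$ by at most $|\sigma_p|+\sqrt{2\Theta_p(m)}$. With $b_\ell=|\mathcal S_p\cap\Gamma_\ell|/|T|$, we obtain
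\begin{equation}\label{eq:sieve}
\mathcal E_p\le3\sqrt{\Theta_p(m)}+u_p+\sum_{\ell>w,\ \ell\mid\#\Gamma}b_\ell .
\end{equation}
The first term has mean $o(1)$, by \eqref{eq:mom}.

For $\ell\mid\#\Gamma$, choose a character $\chi$ of order $\ell$ which is trivial on $\Gamma_\ell$. Then
\begin{equation}\label{eq:bl}
b_\ell\le\frac1\ell\sum_{j=0}^{\ell-1}S_p(\chi^j)\le\frac2\ell+\sqrt{\frac{2\Theta_p(\ell)}{\ell}} .
\end{equation}
Put $Z=\log X\,(\log\log X)^{1/2}$ and $\mathcal L=H^{c_1/8}$. We use \eqref{eq:bl} for $\ell\le\mathcal L$. The terms $2/\ell$ add up to at most $2u_p$. We show that everything else is negligible, in three ranges.

\emph{The range $\ell\le Z$.} By \eqref{eq:mom} and Cauchy--Schwarz,
\[
\Av\sum_{\ell\le Z}\sqrt{\frac{\Theta_p(\ell)}\ell}\ll\sum_{\ell\le Z}\Big(\frac{\log\ell}{\ell\log X}\Big)^{1/2}\ll\Big(\frac{Z}{\log Z\,\log X}\Big)^{1/2}=o(1).
\]

\emph{The range $Z<\ell\le\mathcal L$.} Here $s_\ell\ge4$. Discard the primes $p$ for which $(1+\Theta_p(\ell))^{s_\ell}>\ell^2$ for some $\ell$ in this range. By \eqref{eq:mom} they have measure $O(\sum_{\ell>Z}\ell^{-2})=o(1)$. For the other primes, $\Theta_p(\ell)\le\ell^{2/s_\ell}-1$.

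If $\ell\le(\log X)^8$, this and \eqref{eq:sm} give $\Theta_p(\ell)\ll(\log\ell)^2/\log X$. Hence
\[
\sum_{\substack{Z<\ell\le(\log X)^8\\ \ell\mid\#\Gamma}}\sqrt{\frac{\Theta_p(\ell)}\ell}\ll\frac1{\sqrt{Z\log X}}\sum_{\ell\mid\#\Gamma}\log\ell\ll\Big(\frac{\log X}{Z}\Big)^{1/2}=o(1).
\]
If $\ell>(\log X)^8$, then $\Theta_p(\ell)\le\ell^{1/2}$, so $\sqrt{\Theta_p(\ell)/\ell}\le(\log X)^{-2}$. Since $\#\Gamma$ has $O(\log X)$ prime factors, these terms add up to $o(1)$.

\emph{The range $\ell>\mathcal L$.} Apply Lemma \ref{lem:large} to dyadic intervals $(X_1,2X_1]$ with $X^{4\gamma}\le X_1\le X$. Take $\alpha=(\log X)^{-2}$, and take $k$, depending only on $\gamma$, so large that $X^{2/k}\le\mathcal L^{1/2}$. Each interval contains $O(X_1\mathcal L^{-1/3})$ exceptional primes. They have total measure $o(1)$, and we discard them. For the other primes $b_\ell\le2(\log X)^{-2}$, so these terms also add up to $o(1)$.

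Going back to \eqref{eq:sieve} and using Lemma \ref{lem:u}, we find
\[
\Av\,\mathcal E_p\le3\,\Av\,u_p+o(1)\ll1/w+o(1).
\]
As $w$ is arbitrary, the theorem follows. \qed

\subsubsection{Proof of Theorem \ref{thm:max}}

We may assume that $\varepsilon\le1/4$. Fix $0<\theta<1$ and take $\gamma=\varepsilon\theta$. The indices of the subgroups $\Gamma_\ell$ are pairwise coprime, so
\[
\rho_p=\prod_{\ell\mid\#\Gamma}\Big(1-\frac1{[\Gamma:\Gamma_\ell]}\Big)\ge(1-u_p)\prod_{\ell\le w}\Big(1-\frac1\ell\Big).
\]
Thus $\rho_p\ge1/(2w)$ whenever $u_p\le1/2$. By Lemma \ref{lem:u} and Theorem \ref{thm:count}, the primes with $\mathcal M_p(H)=0$ have measure $O(1/w)+o(1)$. This holds for every $w$, so their measure is $o(1)$.

Now let $X^\theta<p\le X$. Then $p>X^{4\gamma}$ and $H\le p^\varepsilon$, so $r(E,p)>p^\varepsilon$ forces $\mathcal M_p(H)=0$. The primes $p\le X^\theta$ contribute $\theta\log X+O(1)$ to the sum in Theorem \ref{thm:max}. That sum is therefore at most $(\theta+o(1))\log X$, and $\theta$ is arbitrary. The statement on Dirichlet density follows by partial summation. \qed

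\end{document}
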